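\documentclass{amsart}
\usepackage{amssymb,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Cat}{\mathrm{Cat}^{\mathrm{perf}}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\Kcn}{K^{\mathrm{cn}}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\ox}{\otimes}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\nat}{nat}
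\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\title{Topological cyclic homology as the limit of a Goodwillie tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Expand algebraic $K$-theory in a Goodwillie tower about a small stable $\infty$-category $\C$, and evaluate the tower at the zero category. We prove that the limit is the fiber of the cyclotomic trace $K(\C)\to\TC(\C)$. This holds after $p$-completion for every $\C$, and integrally whenever $\THH(\C)$ is bounded below. Topological cyclic homology and the trace can therefore be constructed from $K$-theory alone. In the bounded below case we deduce a universal property of the trace, and we find that the spectrum of natural endomorphisms of $\TC$ is $\TC(\Sph)$. For connective rings we obtain a cosimplicial formula for $\TC$ in terms of the $K$-theory of free algebras.
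\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a connective ring spectrum. Write $A_R(X)$ for Waldhausen's $K$-theory of a space $X$ with coefficients in $R$, so that $A_R(X)=K(R\ox\Sigma^\infty_+\Omega X)$ for connected $X$. The $2$-skeleton of $\Delta^m$ is equivalent to a wedge of $\binom m3$ two-spheres. We therefore have a cosimplicial spectrum
\[
[m]\longmapsto A_R(\sk_2\Delta^m)\simeq K\bigl(R\langle x_1,\dots,x_{\binom m3}\rangle\bigr),\qquad |x_i|=1,
\]
whose terms are the $K$-theories of free associative algebras. It will follow from our results that its homotopy limit is the fiber of the cyclotomic trace:
\[
\holim_\Delta A_R(\sk_2\Delta^\bullet)\simeq\fib\bigl(K(R)\to\TC(R)\bigr).
\]
The left side involves no Hochschild homology, circle action or Frobenius map.

By work of Eldred \cite{El}, the left side is the limit of the Taylor tower of $A_R$ at the empty set, which lies outside the radius of convergence. Eldred asked what the limit of a Taylor tower tells us in that range \cite[Remark 1.7]{El}. For the identity functor at a connected space, the limit is the Bousfield--Kan completion \cite{AK,El}. For $K$-theory at the empty set, we show that it recovers the cyclotomic trace. We do this for arbitrary stable $\infty$-categories, where neither analyticity nor the Dundas--Goodwillie--McCarthy theorem is available.

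Here is the notation for the statements. Let $\Cat$ be the $\infty$-category of small idempotent complete stable $\infty$-categories. For $\C\in\Cat$ and a finite complex $X$, let $\C\ox X$ be the colimit of the constant diagram on $X$ with value $\C$. Thus $\C\ox\ast=\C$ and $\C\ox\emptyset=0$. A functor $E$ on $\Cat$ gives a functor of unbased spaces
\[
E_\C(X):=E(\C\ox X).
\]
We write $K$ for nonconnective $K$-theory, and we take $A_R$ to be $K_{\Perf(R)}$. We write $\TC$ for Goodwillie's integral form of the topological cyclic homology of B\"okstedt, Hsiang and Madsen, and $\Kinv$ for the fiber of the trace $K\to\TC$.

The Taylor tower of $K_\C$ has stages $P_nK_\C$, layers $D_nK_\C$ and limit $P_\infty K_\C$. Its bottom stage is constant with value $K(\C)$. Set
\[
\widehat K(\C):=\cofib\bigl(P_\infty K_\C(\emptyset)\to K(\C)\bigr).
\]
This is the sum of the nonconstant terms, up to sign, of the Taylor series of $K$ about $\C$ evaluated at $0$. If the series converged to $K(0)=0$, then $K(\C)\to\widehat K(\C)$ would be an equivalence.

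We first compute the terms. Let $\overline X=\fib(\Sigma^\infty_+X\to\Sph)$. This is $\Sigma^\infty X$ if $X$ has a base point, and it is $\Sph^{-1}$ if $X$ is empty.

\begin{thm}\label{thm:layers}
For every $\C\in\Cat$ and $n\geq1$, the trace induces a natural equivalence
\[
D_nK_\C(X)\simeq\Sigma\bigl(\THH(\C)\ox(\Sigma^{-1}\overline X)^{\ox n}\bigr)_{hC_n}.
\]
\end{thm}

Our main theorem computes the sum.

\begin{thm}\label{thm:main}
The cyclotomic trace factors naturally as
\[
K(\C)\longrightarrow\widehat K(\C)\overset{\tau}{\longrightarrow}\TC(\C).
\]
\begin{enumerate}
\item For every $\C\in\Cat$ and every prime $p$, the map $\tau$ is an equivalence after $p$-completion.
\item If $\THH(\C)$ is bounded below, then $\tau$ is an equivalence. In this case the Taylor tower of $\Kinv_\C$ is constant, and the Taylor tower of $\TC_\C$ converges at the empty set and at every simply connected finite complex.
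\end{enumerate}
\end{thm}

The hypothesis of (2) holds for connective ring spectra, and for perfect complexes on quasi-compact quasi-separated schemes.

Together the theorems resolve $\TC$ by the invariants
\[
K^{[n]}(\C):=\cofib\bigl(P_nK_\C(\emptyset)\to K(\C)\bigr).
\]
By construction these are localizing and commute with filtered colimits. Figure \ref{fig:tower} shows the tower and its fibers, with $\bar\rho_n$ the reduced real regular representation of $C_n$.

\begin{figure}[h]
\[
\begin{array}{ccccccc}
&&(\THH\ox S^{-2\bar\rho_3})_{hC_3}&&(\THH\ox S^{-2\bar\rho_2})_{hC_2}&&\THH\\
&&\downarrow&&\downarrow&&\|\\
\widehat K\to\cdots&\to&K^{[3]}&\to&K^{[2]}&\to&K^{[1]}
\end{array}
\]
\caption{The Taylor series of $K$-theory at the zero category}
\label{fig:tower}
\end{figure}

We turn to the consequences of Theorem \ref{thm:main}, beginning with the formula above.

\begin{cor}\label{cor:cosimp}
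For a connective ring spectrum $R$ and every $k\geq2$,
\[
\Kinv(R)\simeq\holim_\Delta A_R(\sk_k\Delta^\bullet).
\]
\end{cor}

\begin{proof}
Let $\C=\Perf(R)$. By the Dundas--Goodwillie--McCarthy theorem (see Section \ref{sec:cyc}), $\Kinv_\C$ is constant on simply connected spaces. With Theorem \ref{thm:main}(2), this shows that the tower of $A_R$ converges at each $\sk_k\Delta^m$. For an $n$-excisive functor $F$ one has $F(X)\simeq\holim_\Delta F(\sk_k\Delta^\bullet\ast X)$ \cite[Corollary 1.3]{El}. Apply this to $F=P_nA_R$ at $X=\emptyset$, and take the limit over $n$. We get
\[
P_\infty A_R(\emptyset)\simeq\holim_\Delta A_R(\sk_k\Delta^\bullet).
\]
The left side is $\Kinv(R)$ by Theorem \ref{thm:main}(2).
\end{proof}

Let $\B\subset\Cat$ be the full subcategory of those $\C$ with $\THH(\C)$ bounded below. It is closed under $-\ox X$, by \eqref{eq:kunneth} below. Call a functor $E$ from $\B$ to spectra \emph{convergent} if $P_\infty E_\C(\emptyset)=0$ for all $\C$. Call it \emph{flat} if $D_nE_\C=0$ for all $\C$ and all $n\geq1$. We write $\nat$ for the spectrum of natural transformations, formed in a larger universe.

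\begin{cor}\label{cor:univ}
On $\B$, the cyclotomic trace is the initial map from $K$ to a convergent functor, and $\Kinv\to K$ is the terminal map from a flat functor to $K$.
\end{cor}

\begin{proof}
Theorem \ref{thm:main}(2) says that $\TC$ is convergent and $\Kinv$ is flat. So it suffices to show that $\nat(N,E)=0$ when $N$ is flat and $E$ is convergent.

For any functor $G$, put $G^\flat(\C)=P_\infty G_\C(\emptyset)$. Projection to $P_0$ gives a map $\epsilon_G\colon G^\flat\to G$, natural in $G$. Since $\epsilon_N$ is an equivalence, so is the map
\[
\epsilon_N^*\colon\mathrm{Map}(N,E)\to\mathrm{Map}(N^\flat,E).
\]
By naturality of $\epsilon$, this map factors through $\mathrm{Map}(N^\flat,E^\flat)$, which is contractible. Hence $\mathrm{Map}(N,E)$ is contractible. The same holds for every suspension of $E$.
\end{proof}

\begin{cor}\label{cor:ops}
For functors on $\B$, evaluation on the unit class of $\TC(\Sph)$ gives equivalences
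\[
\nat(\TC,\TC)\simeq\TC(\Sph),\qquad \nat(\TC,\THH)\simeq\Sph.
\]
\end{cor}

\begin{proof}
Let $E$ be $\TC$ or $\THH$. Both are convergent; for $\THH$ this follows from Lemma \ref{lem:null} and \eqref{eq:kunneth}. Let $\Kcn$ be connective $K$-theory. The values of $K/\Kcn$ are uniformly bounded above, so its derivatives \eqref{eq:deriv} vanish and it is flat. The preceding proof gives
\[
\nat(\TC,E)\simeq\nat(K,E)\simeq\nat(\Kcn,E).
\]

The iterated $S_\bullet$-construction builds $\Kcn$, by colimits and shifts, from functors $\Sigma^\infty_+\mathrm{Map}(\mathcal D,-)$ with $\mathcal D\in\Cat$ freely generated by a finite poset. By additivity $\THH(\mathcal D)$ is a finite sum of spheres, so $\mathcal D\in\B$. By the Yoneda lemma, $\nat(\Kcn,E)$ is therefore the same on $\B$ as on $\Cat$.

On $\Cat$, evaluation on the unit gives $\nat(\Kcn,E')\simeq E'(\Sph)$ for every additive invariant $E'$ that preserves filtered colimits \cite[\S10]{BGT}. This conclusion passes to limits of functors $E'$. Finally, $\TC$ is built by limits from the invariants $\THH^{C_{p^k}}$, which are of this kind.
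\end{proof}

The Dundas--Goodwillie--McCarthy theorem also acquires a converse. For a small additive $\infty$-category $\A$, define $K(\A)$ and $\TC(\A)$ using its idempotent complete stable envelope. Call a functor from such categories to spectra \emph{truncating} if it inverts the additive functors that induce equivalences of homotopy categories. Elmanto and Sosnilo \cite{ES} showed that $\Kinv$ is truncating in this sense.

\begin{cor}\label{cor:trunc}
On small additive $\infty$-categories, $\Kinv\to K$ is the terminal map from a truncating functor to $K$. Equivalently, the cyclotomic trace is terminal among the maps out of $K$ whose fiber is truncating.
\end{cor}

\begin{proof}
The stable envelope is a left adjoint, so it commutes with $-\ox X$. Its values have connective $\THH$. Hence $\TC$ is convergent on additive $\infty$-categories.

For connected $X$, the category $\A\ox X$ has the objects of $\A$ and mapping spectra $\A(a,b)\ox\Sigma^\infty_+\Omega X$. If $X$ is simply connected, then $\A\ox X\to\A$ is an equivalence on homotopy categories. So for truncating $N$ the functor $N_\A$ is constant on simply connected spaces, and $N$ is flat by (G4) below. The proof of Corollary \ref{cor:univ} applies unchanged and gives $\nat(N,\TC)=0$.
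\end{proof}

\begin{rem}
For $\C\in\B$, the tower of $K_\C$ converges at $\emptyset$ exactly when the cyclotomic trace is an equivalence. This answers Eldred's question for $K$-theory at the empty set.

The bound $k\geq2$ in Corollary \ref{cor:cosimp} is sharp. On graphs, $A_\Q$ agrees with the excisive functor $K(\Q)\ox\Sigma^\infty_+X$ \cite{Wa}. So the homotopy limit vanishes for $k\leq1$, whereas $\Kinv(\Q)\neq0$.

When $\THH(\C)$ is not bounded below, our proof shows that the cofiber of $\tau$ is rational. We do not claim that it vanishes.
\end{rem}

\noindent\textit{Note on earlier descriptions of the trace by $K$-theory.}
The closest precedent is rational. Corti\~nas \cite{Co} identified the positive homotopy groups of the fiber of the rational Jones--Goodwillie character with the hypercohomology of $K$-theory on a noncommutative infinitesimal site. Corollaries \ref{cor:cosimp} and \ref{cor:trunc} are integral relatives of his theorem. Betley and Schlichtkrull \cite{BS} and McCandless \cite{Mc} recover $\mathrm{TR}$ of a connective ring from the $K$-theory of truncated polynomial algebras; one then needs further operators to pass to $\TC$. Efimov \cite{Ef} shows that $\mathrm{TR}$ and $\TC$, restricted to connective ring spectra, are corepresentable in localizing motives. Blumberg, Gepner and Tabuada \cite{BGT} characterize the trace as a map, with $\TC$ given. To our knowledge Theorem \ref{thm:main} is new even for $\C=\Perf(\Sph)$, and no earlier description of $\TC$ by $K$-theory covers all stable $\infty$-categories.

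\medskip

\noindent\textit{Note on earlier computations of the layers.}
For connective rings, Theorem \ref{thm:layers} is known from work of Goodwillie \cite{GC3} and of Lindenstrauss and McCarthy \cite{LM}. The latter identify the whole tower in the bimodule direction in terms of $\mathrm{TR}$. The first derivative of $K$-theory is the Dundas--McCarthy theorem \cite{DM}, which Harpaz, Nikolaus and Saunier \cite{HNS} extended to all stable $\infty$-categories. We include a proof of Theorem \ref{thm:layers} because we need its compatibility with the trace. The ideas in that proof are borrowed: the reduction by cyclic invariance comes from trace theories \cite{Ka,HNS}, and the passage from first to higher derivatives comes from \cite{GC3}.

\subsection{Organization}
Section \ref{sec:bkgd} collects the facts we use about calculus, cyclotomic spectra and free loop spaces. We prove Theorem \ref{thm:layers} in Section \ref{sec:layers} and Theorem \ref{thm:main} in Section \ref{sec:main}.

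\section{Background}\label{sec:bkgd}

All limits and colimits are homotopy invariant. Ring spectra are associative, and they need not be connective unless we say so.

\subsection{Taylor towers}
Our functors are defined on unbased finite complexes, including the empty one. They take values in a presentable stable $\infty$-category. For such an $F$, set
\[
T_nF(X)=\lim_{\emptyset\neq U\subset\{0,\dots,n\}}F(U\ast X),\qquad P_nF=\colim_jT_n^jF.
\]
Let $D_nF=\fib(P_nF\to P_{n-1}F)$. A functor $F$ is \emph{$n$-homogeneous} if it is $n$-excisive and $P_{n-1}F=0$. The $n$th derivative is the linearized cross effect
\begin{equation}\label{eq:deriv}
\partial_nF=\colim_j\,\Omega^{nj}\mathrm{cr}_nF(S^j,\dots,S^j).
\end{equation}
We use the following facts; see \cite[\S6.1]{HA} for general targets.

\begin{itemize}
\item[(G1)] The map $F\to P_nF$ is initial among maps to $n$-excisive functors \cite[Theorem 1.8]{GC3}. Hence a map from an $n$-homogeneous functor to an $n$-excisive functor $G$ lifts uniquely to $D_nG$. Composing with an exact functor preserves $n$-excisiveness. Composing with a functor that preserves colimits commutes with $P_n$, $D_n$ and $\partial_n$.
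\item[(G2)] The smash product of an $n$-excisive functor and an $m$-excisive functor is $(n+m)$-excisive \cite[Proposition 3.4]{GC2}.
\item[(G3)] We have $\partial_nF\simeq\partial_nP_nF\simeq\partial_nD_nF$ and $D_nF(X)\simeq(\partial_nF\ox\overline X^{\ox n})_{h\Sigma_n}$. If $F$ is $n$-excisive, then $\partial_nF\simeq\mathrm{cr}_nF(S^0,\dots,S^0)$ \cite[\S\S3--6]{GC3}. So on $n$-excisive functors, $\partial_n$ commutes with every exact functor.
\item[(G4)] Let $F$ take values in spectra. Suppose there is a constant $c$ such that $F(X)$ is $((n+1)k-c)$-connective for every $k\geq1$ and every $k$-connected $X$. Then $P_nF=0$ \cite[Proposition 1.6]{GC3}.
\end{itemize}

\subsection{Circle actions}
Let $\TT$ be the circle group. A \emph{$\TT$-spectrum} is a spectrum with a $\TT$-action. There is a norm cofiber sequence
\[
\Sigma W_{h\TT}\to W^{h\TT}\to W^{t\TT}.
\]
Call $W$ \emph{free} if it has the form $\TT_+\ox V$. The smash product of a free $\TT$-spectrum with any $\TT$-spectrum is free. For free $W$, the norm maps for $\TT$ and for its finite subgroups are equivalences. In particular $(\TT_+\ox V)^{h\TT}\simeq\Sigma V$, naturally in $V$.

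The fiber of the profinite completion $Y\to\prod_pY^\wedge_p$ of a spectrum is $\map(H\Q,Y)$. Call $Y$ \emph{complete} if this fiber vanishes. Complete spectra are closed under limits, shifts and extensions.

\begin{lem}\label{lem:complete}
If $V$ is a bounded below spectrum with a $C_n$-action, then $(\TT_+\ox_{C_n}V)^{t\TT}$ is complete.
\end{lem}

\begin{proof}
The Wirthm\"uller equivalence identifies it with $\Sigma V^{tC_n}$. We have $V^{tC_n}\simeq\lim_j(\tau_{\leq j}V)^{tC_n}$ by \cite[Lemma I.2.6]{NS}. The homotopy groups of each term are killed by a power of $n$, so each term is complete.
\end{proof}

\begin{lem}\label{lem:norm}
Let $W$ be an $n$-homogeneous functor to $\TT$-spectra with $\partial_nW$ free. Then the norm maps lift to equivalences
\[
\Sigma W_{h\TT}\simeq D_n(W^{h\TT}),\qquad W_{hC_m}\simeq D_n(W^{hC_m}).
\]
\end{lem}

\begin{proof}
By (G1), the orbit functors are $n$-homogeneous, the fixed point functors are $n$-excisive, and the lifts exist. By (G3), the maps induced on $\partial_n$ are the norm maps of $\partial_nW$. These are equivalences.
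\end{proof}

\subsection{Cyclotomic spectra and the trace}\label{sec:cyc}
Let $\Cyc$ be the presentable stable $\infty$-category of genuine cyclotomic spectra \cite[\S\S II.3--II.4]{NS}. The underlying $\TT$-spectrum and the genuine fixed points $W\mapsto W^{C_{p^k}}$ preserve colimits. There are natural cofiber sequences
\begin{equation}\label{eq:fund}
W_{hC_{p^k}}\longrightarrow W^{C_{p^k}}\overset{\sR}{\longrightarrow}W^{C_{p^{k-1}}},
\end{equation}
where the last term is zero for $k=0$. The composite $W_{hC_{p^k}}\to W^{C_{p^k}}\to W^{hC_{p^k}}$ is the norm.

The inclusions of fixed points $\sF\colon W^{C_{p^k}}\to W^{C_{p^{k-1}}}$ commute with $\sR$, and they lie over the restriction maps of homotopy fixed points. One defines $\TC(W;p)$ as the fiber of $\sR-1$ on $\lim_{\sF}W^{C_{p^k}}$, or equivalently as the fiber of $\sF-1$ on $\lim_{\sR}W^{C_{p^k}}$. Integral $\TC$ is the exact functor defined by the pullback
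\begin{equation}\label{eq:TC}
\begin{CD}
\TC(W)@>>>W^{h\TT}\\
@VVV@VVV\\
\prod_p\TC(W;p)^\wedge_p@>>>\prod_p(W^{h\TT})^\wedge_p.
\end{CD}
\end{equation}
The bottom map comes from $\TC(W;p)\to\lim_kW^{hC_{p^k}}$, using that the restriction $W^{h\TT}\to\lim_kW^{hC_{p^k}}$ is a $p$-adic equivalence. Thus $\TC(W)^\wedge_p\simeq\TC(W;p)^\wedge_p$. For bounded below $W$, this definition agrees with that of Nikolaus and Scholze \cite[\S II.4]{NS}.

A \emph{localizing invariant} is a functor on $\Cat$ that sends exact sequences to cofiber sequences. We abbreviate $E(\Perf(R))$ to $E(R)$. Both $K$ and $\THH\colon\Cat\to\Cyc$ are localizing and preserve filtered colimits \cite{BGT,BM}. The cyclotomic trace is a natural map $K(\C)\to\TC(\C):=\TC(\THH(\C))$ \cite{BHM,DGM,BGT}. Composing with the top map of \eqref{eq:TC} and taking the adjoint gives a map of $\TT$-spectra
\[
t\colon K\to\THH,
\]
where $\TT$ acts trivially on $K$.

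We need the following case of the Dundas--Goodwillie--McCarthy theorem \cite[Theorem 7.0.0.2]{DGM}: \emph{if a map of connective ring spectra is an isomorphism on $\pi_0$, then it induces an equivalence on $\Kinv$.} Such a map is an isomorphism on negative $K$-groups, so either version of $K$-theory may be used here.

\subsection{The free loop space}
Let $LX$ be the free loop space of $X$, and let $H(X)=\Sigma^\infty_+LX$, with $\TT$ acting by rotation. The cyclic bar construction of the path groupoid of $X$ is $LX$ \cite{G85}. Morita invariance and the K\"unneth formula then give an equivalence of $\TT$-spectra, natural in $\C$ and $X$:
\begin{equation}\label{eq:kunneth}
\THH_\C(X)\simeq\THH(\C)\ox H(X).
\end{equation}

The functor $H$ is $1$-analytic \cite[\S4]{GC2}, so its tower converges at simply connected spaces \cite[Theorem 1.13]{GC3}. For a connected based space $Y$, the ring $\Sigma^\infty_+\Omega\Sigma Y$ is the free algebra on $\Sigma^\infty Y$. Splitting its cyclic bar construction by weight gives the natural equivariant splitting of Carlsson and Cohen \cite{CC}:
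\[
H(\Sigma Y)\simeq\Sph\oplus\bigoplus_{n\geq1}\TT_+\ox_{C_n}(\Sigma^\infty Y)^{\ox n}.
\]
This determines the derivatives of $H$, so by (G3)
\begin{equation}\label{eq:DH}
D_nH(X)\simeq\TT_+\ox_{C_n}(\Sigma^{-1}\overline X)^{\ox n}.
\end{equation}
In particular $\partial_nH$ is a sum of $(n-1)!$ copies of $\TT_+\ox\Sph^{-n}$. Hence $\partial_n\THH_\C$ is free.

We always form the Taylor tower of $\THH_\C$ in $\Cyc$. By (G1), its underlying tower of $\TT$-spectra is $\THH(\C)\ox P_nH$. Put
\[
\Pi_n(X):=\TC\bigl(P_n\THH_\C(X)\bigr).
\]
This is an $n$-excisive functor under $\TC_\C$. We thus obtain maps of towers, natural in $\C$,
\begin{equation}\label{eq:compare}
P_nK_\C\longrightarrow P_n\TC_\C\longrightarrow\Pi_n.
\end{equation}
At $n=0$ the composite is the cyclotomic trace $K(\C)\to\TC(\C)$.

\section{Proof of Theorem \ref{thm:layers}}\label{sec:layers}

We prove the theorem in the following more precise form.

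\medskip
\noindent\textbf{Theorem \ref{thm:layers}.} \textit{Let $\C\in\Cat$, let $n\geq1$, and put $W=D_n\THH_\C$. The map $t$ and the norm give equivalences}
\[
D_nK_\C\overset{\sim}{\longrightarrow}D_n(W^{h\TT})\overset{\sim}{\longleftarrow}\Sigma W_{h\TT}
=\Sigma\bigl(\THH(\C)\ox(\Sigma^{-1}\overline X)^{\ox n}\bigr)_{hC_n}.
\]

The plan is to reduce to the case $n=1$ and $\C=\Perf(\Sph)$, where we may replace $K$ by $\TC$. So we begin with $\TC$.

\subsection{The tower of $\TC$ in the bounded below case}
The first lemma abstracts an argument that goes back to \cite{BHM}.

\begin{lem}\label{lem:split}
Let $W\in\Cyc$, and let $g\colon\{W^{C_{p^k}},\sF\}\to\{B_k\}$ be a map of towers of spectra. Suppose that each composite $W_{hC_{p^k}}\to W^{C_{p^k}}\to B_k$ is an equivalence. Then $g$ induces an equivalence $\TC(W;p)\simeq\lim_kB_k$.

In particular, if $W$ is free as a $\TT$-spectrum, then $\TC(W)\simeq W^{h\TT}$.
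\end{lem}

\begin{proof}
Put $B_k=0$ for $k<0$. By \eqref{eq:fund} and induction on $k$, the map of towers
\[
(g\sR^i)_{i\geq0}\colon W^{C_{p^k}}\longrightarrow\prod_{i\geq0}B_{k-i}
\]
is an equivalence. Let $B=\lim_kB_k$. In the limit we get $\lim_\sF W^{C_{p^k}}\simeq\prod_{i\geq0}B$, and $\sR$ corresponds to the shift $s(b_0,b_1,\dots)=(b_1,b_2,\dots)$. The fiber of $s-1$ projects by an equivalence to the initial factor $B$.

If $W$ is free, we may take $B_k=W^{hC_{p^k}}$. The bottom map of \eqref{eq:TC} is then an equivalence, and so is the top map.
\end{proof}

\begin{lem}\label{lem:conn}
If $W\in\Cyc$ is $c$-connective and $W^{t\TT}$ is complete, then $\TC(W)$ is $(c-1)$-connective.
\end{lem}

\begin{proof}
By \eqref{eq:fund}, each $W^{C_{p^k}}$ is $c$-connective and $\sR$ is onto on $\pi_c$. So $\lim_\sR W^{C_{p^k}}$ is $c$-connective, and the lower left corner of \eqref{eq:TC} is $(c-1)$-connective. The common fiber of the vertical maps is $\map(H\Q,W^{h\TT})$. Since $W^{t\TT}$ is complete, this is $\map(H\Q,\Sigma W_{h\TT})$, which is $c$-connective.
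\end{proof}

\begin{prop}\label{prop:bb}
Suppose that $\THH(\C)$ is bounded below. Then $P_n\TC_\C\to\Pi_n$ is an equivalence for every $n$, and the tower of $\TC_\C$ converges at simply connected finite complexes.
\end{prop}

\begin{proof}
Let $\THH(\C)$ be $b$-connective, and let $X$ be $k$-connected with $k\geq1$. By \eqref{eq:DH}, the layer $D_mH(X)$ is $mk$-connective. The tower of $H$ converges at $X$, so the fiber of $H(X)\to P_nH(X)$ is $(n+1)k$-connective. Hence the cyclotomic spectrum
\[
Z_n=\fib\bigl(\THH_\C(X)\to P_n\THH_\C(X)\bigr)
\]
is $(b+(n+1)k)$-connective.

The connectivity of $Z_m$ tends to infinity with $m$. So both $\lim_m(Z_m)_{h\TT}$ and $\lim_mZ_m^{h\TT}$ vanish, and
\[
Z_n^{t\TT}\simeq\lim_{m\geq n}(Z_n/Z_m)^{t\TT}.
\]
Each $Z_n/Z_m$ is a finite extension of layers of $\THH_\C$. By \eqref{eq:DH} and Lemma \ref{lem:complete}, the spectrum $Z_n^{t\TT}$ is complete.

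Lemma \ref{lem:conn} now shows that the fiber $\TC(Z_n)$ of $\TC_\C(X)\to\Pi_n(X)$ is $(b-1+(n+1)k)$-connective. The first claim follows from (G4). The second follows by letting $n$ grow.
\end{proof}

\begin{cor}\label{cor:base}
For $\C=\Perf(\Sph)$, the map $t$ induces an equivalence $\partial_1K_\C\to(\partial_1\THH_\C)^{h\TT}$.
\end{cor}

\begin{proof}
The map is the composite
\[
\partial_1K_\C\to\partial_1\TC_\C\to\partial_1\Pi_1\simeq\TC(\partial_1\THH_\C)\to(\partial_1\THH_\C)^{h\TT}.
\]
The first arrow is an equivalence by the Dundas--Goodwillie--McCarthy theorem, applied to $\Sigma^\infty_+\Omega S^j\to\Sph$ for $j\geq2$. The second is an equivalence by Proposition \ref{prop:bb}, and the last by Lemma \ref{lem:split}.
\end{proof}

\subsection{The first derivative at an arbitrary ring}
Let $R$ be a ring spectrum and $M$ an $R$-bimodule. Let $R\langle M\rangle=\bigoplus_{w\geq0}M^{\ox_Rw}$ be the tensor algebra. For a localizing invariant $E$ that preserves filtered colimits, put
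\[
\widetilde E(R;M)=\cofib\bigl(E(R)\to E(R\langle M\rangle)\bigr),\qquad
dE(R;M)=\colim_j\Omega^j\widetilde E(R;\Sigma^jM).
\]
As a functor of $M$, the linearization $dE(R;M)$ is exact and preserves filtered colimits. It therefore preserves all colimits.

\begin{lem}\label{lem:weight}
There is an equivalence of $\TT$-spectra $d\THH(R;M)\simeq\TT_+\ox\THH(R;M)$, natural in the pair $(R,M)$.
\end{lem}

\begin{proof}
The cyclic bar construction of the graded ring $R\langle M\rangle$ splits by weight. The part of weight $0$ gives $\THH(R)$. In each simplicial degree, the part of weight $w$ is a sum of diagonals of functors that are exact in each of $w$ variables. For $w\geq2$ its linearization vanishes.

In degree $q$, the part of weight $1$ is
\[
\bigoplus_{i=0}^qR^{\ox i}\ox M\ox R^{\ox(q-i)}.
\]
The cyclic operator permutes the summands freely. The summands with $i=0$ form the Hochschild simplicial spectrum of $(R,M)$. So the part of weight $1$ is the free cyclic object on this simplicial spectrum, and its realization is $\TT_+\ox\THH(R;M)$. This is already exact in $M$.
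\end{proof}

\begin{lem}\label{lem:cyclic}
Let $P$ be an $(R,S)$-bimodule and $Q$ an $(S,R)$-bimodule. There is an equivalence
\[
\widetilde E(R;P\ox_SQ)\simeq\widetilde E(S;Q\ox_RP),
\]
natural in $P$, $Q$ and $E$.
\end{lem}

\begin{proof}
Let $\Lambda=(R\times S)\langle P\oplus Q\rangle$, and let $e$ be the idempotent $(1,0)$. The right module $e\Lambda$ has endomorphism ring $e\Lambda e\simeq R\langle P\ox_SQ\rangle$. So it generates a thick subcategory of $\Perf(\Lambda)$ equivalent to $\Perf(R\langle P\ox_SQ\rangle)$.

The quotient is generated by the image of $(1-e)\Lambda$. Regard $S$ as a $\Lambda$-module through the augmentation. There is a cofiber sequence of right $\Lambda$-modules
\[
Q\ox_Re\Lambda\to(1-e)\Lambda\to S.
\]
Its first term lies in the localizing subcategory generated by $e\Lambda$, and $\map_\Lambda(e\Lambda,S)=0$. Hence the endomorphism ring of $(1-e)\Lambda$ in the quotient is $\map_\Lambda((1-e)\Lambda,S)\simeq S$. This gives an exact sequence
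\[
\Perf(R\langle P\ox_SQ\rangle)\to\Perf(\Lambda)\to\Perf(S),
\]
natural in $P$ and $Q$.

Apply $E$, and compare with the same sequence for $P=Q=0$. We obtain
\[
\widetilde E(R;P\ox_SQ)\simeq\widetilde E(R\times S;P\oplus Q).
\]
The right side is symmetric under exchanging $(R,P)$ with $(S,Q)$.
\end{proof}

\begin{prop}\label{prop:first}
For every ring spectrum $R$ and bimodule $M$, the map $t$ induces an equivalence $dK(R;M)\to d\THH(R;M)^{h\TT}$.
\end{prop}

\begin{proof}
Let $\delta(R;M)$ be the cofiber. By Lemma \ref{lem:weight} the target is $\Sigma\THH(R;M)$, so $\delta(R;-)$ preserves colimits.

We have $\Sph\langle\Sigma^\infty Y\rangle\simeq\Sigma^\infty_+\Omega\Sigma Y$, naturally in the connected based space $Y$. Hence $dE(\Sph;\Sph)\simeq\Sigma\partial_1E_{\Perf(\Sph)}$, naturally in $E$. Corollary \ref{cor:base} gives $\delta(\Sph;\Sph)=0$. It follows that $\delta(\Sph;M)=0$ for every spectrum $M$.

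In Lemma \ref{lem:cyclic}, take $S=\Sph$ and $Q=R$. Linearize in $P$, and evaluate at $P=R$. This gives $dE(R;R\ox R)\simeq dE(\Sph;R)$, naturally in $E$. So $\delta(R;R\ox R)=0$. The bimodule $R\ox R$ generates all bimodules under colimits and shifts, so $\delta(R;-)=0$.
\end{proof}

\subsection{The higher derivatives}

\begin{prop}\label{prop:higher}
For every $\C\in\Cat$ and $n\geq1$, the map $t$ induces an equivalence $\partial_nK_\C\to(\partial_n\THH_\C)^{h\TT}$.
\end{prop}

\begin{proof}
Both sides preserve filtered colimits in $\C$. For the target, this follows from \eqref{eq:kunneth} and the freeness of $\partial_nH$. Every $\C$ is the filtered union of its thick subcategories on one generator. We may therefore assume that $\C=\Perf(R)$.

Let $E$ be $K$ or $\THH$. For connected based $Y$ we have $E_\C(\Sigma Y)\simeq E(R\ox\Sph\langle\Sigma^\infty Y\rangle)$. So $\Sigma^n\partial_nE_\C$ is the $n$th derivative of the functor $Y\mapsto E(R\ox\Sph\langle Y\rangle)$ of spectra. We compute this derivative by linearizing the cross effect in its last variable first.

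For a spectrum $Y$, let $R_Y=R\ox\Sph\langle Y\rangle$, and let $M_Y$ be the $R_Y$-bimodule $R\ox\Sph\langle Y\rangle\ox\Sph\langle Y\rangle$. The universal property of tensor algebras gives
\[
R\ox\Sph\langle Y\oplus Y'\rangle\simeq R_Y\langle M_Y\ox Y'\rangle,
\]
naturally in $Y$ and $Y'$. Linearizing in $Y'$ and evaluating at $Y'=\Sph$ yields the functor
\[
G_E(Y)=dE(R_Y;M_Y).
\]
Thus $\Sigma^n\partial_nE_\C\simeq\partial_{n-1}G_E$, where $\partial_0$ means evaluation at $0$.

Proposition \ref{prop:first} gives $G_K\simeq(G_\THH)^{h\TT}$. By Lemma \ref{lem:weight}, the functor $G_\THH$ has the form $\TT_+\ox G'$ for a functor $G'$ to spectra. So the canonical map
\[
\partial_{n-1}\bigl((G_\THH)^{h\TT}\bigr)\to(\partial_{n-1}G_\THH)^{h\TT}
\]
is an equivalence, both sides being $\Sigma\partial_{n-1}G'$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layers}]
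The adjoint of $D_nt$ is a map $D_nK_\C\to W^{h\TT}$. By (G1) it lifts uniquely to $D_n(W^{h\TT})$. By (G3) and Proposition \ref{prop:higher}, the lift is an equivalence on $\partial_n$, and hence an equivalence. Lemma \ref{lem:norm} identifies its target with $\Sigma W_{h\TT}$. The explicit formula comes from \eqref{eq:kunneth} and \eqref{eq:DH}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We must construct $\tau\colon\widehat K(\C)\to\TC(\C)$, and show that it is a $p$-adic equivalence in general and an equivalence in the bounded below case. There are two steps. First we show that the limit of the tower $\Pi_n$ vanishes at the empty set. Then we compare the layers of $P_nK_\C$ and $\Pi_n$.

\subsection{The tower $\Pi_n$ at the empty set}
The layers \eqref{eq:DH} become less connective at $X=\emptyset$ as $n$ grows, so connectivity estimates are of no use here. The following lemma replaces them.

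\begin{lem}\label{lem:null}
For all $n\geq0$ and $m\geq1$, the map $P_{n+m}H(\emptyset)\to P_nH(\emptyset)$ is null as a map of spectra with $C_m$-action.
\end{lem}

\begin{proof}
Let $J(X)=\Sigma^\infty_+X^m$, with $C_m$ permuting the factors. This functor is $m$-excisive, and $J(\emptyset)=0$.

Evaluating a loop at the $m$th roots of unity gives a natural $C_m$-equivariant section of the projection $LX\times X^m\to LX$. So the canonical map $H\to P_nH$ factors equivariantly as
\[
H\longrightarrow H\ox J\longrightarrow P_nH\ox J\longrightarrow P_nH,
\]
where the last map is induced by $X^m\to\ast$.

By (G2), the functor $P_nH\ox J$ is $(n+m)$-excisive. By (G1), the map $H\to P_nH\ox J$ extends over $P_{n+m}H$. The composite
\[
P_{n+m}H\longrightarrow P_nH\ox J\longrightarrow P_nH
\]
is a map under $H$, so by (G1) again it is the map in the tower. At the empty set its middle term is zero.
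\end{proof}

\begin{prop}\label{prop:vanish}
For every $\C\in\Cat$, we have $\lim_n\Pi_n(\emptyset)=0$.
\end{prop}

\begin{proof}
Let $W_n=P_n\THH_\C(\emptyset)$. Its underlying $\TT$-spectrum is $\THH(\C)\ox P_nH(\emptyset)$. By Lemma \ref{lem:null}, every $m$-fold composite in the tower $\{(W_n)_{hC_m}\}_n$ is null. Hence
\[
\lim_n\,(W_n)_{hC_m}=0\qquad\text{for every }m\geq1.
\]
Taking $m=1$ shows that $\lim_nW_n^{h\TT}=0$. Taking $m=p^k$ and using \eqref{eq:fund}, we get $\lim_nW_n^{C_{p^k}}=0$ by induction on $k$. Limits commute with each other and with $p$-completion. So all three towers that define the pullback \eqref{eq:TC} have limit zero.
\end{proof}

\subsection{Comparison of the layers}
Fix $n\geq1$, and put $W=D_n\THH_\C$, a functor to $\Cyc$. On $n$th layers, the composite \eqref{eq:compare} is a map
\[
\tau_n\colon D_nK_\C\longrightarrow\TC(W).
\]
Its composite with $\TC(W)\to W^{h\TT}$ is the adjoint of $D_nt$. As a $\TT$-spectrum,
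\[
W(X)\simeq\TT_+\ox_{C_n}V,\qquad V=\THH(\C)\ox(\Sigma^{-1}\overline X)^{\ox n}.
\]

\begin{prop}\label{prop:padic}
For every $\C\in\Cat$ and every prime $p$, the map $\tau_n$ is an equivalence modulo $p$.
\end{prop}

\begin{proof}
Put $B_k=D_n(W^{hC_{p^k}})$. The restriction maps make these functors into a tower. Genuine fixed points preserve colimits, so $W^{C_{p^k}}$ is $n$-homogeneous. By (G1), the maps $W^{C_{p^k}}\to W^{hC_{p^k}}$ lift uniquely to a map of towers
\[
g\colon\{W^{C_{p^k}},\sF\}\longrightarrow\{B_k\}.
\]
Its restriction to $W_{hC_{p^k}}$ lifts the norm, so it is an equivalence by Lemma \ref{lem:norm}. Lemma \ref{lem:split} gives
\[
\TC(W)/p\simeq\TC(W;p)/p\simeq\lim_kB_k/p.
\]

Under this equivalence, $\tau_n/p$ is given by compatible maps $D_nK_\C/p\to B_k/p$. Because \eqref{eq:TC} commutes, these lift the composites
\[
D_nK_\C/p\to W^{h\TT}/p\to W^{hC_{p^k}}/p.
\]
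Such lifts are unique by (G1). By Theorem \ref{thm:layers}, we may therefore identify $\tau_n/p$ with the reduction modulo $p$ of the map
\begin{equation}\label{eq:res}
D_n(W^{h\TT})\longrightarrow\lim_kD_n(W^{hC_{p^k}})
\end{equation}
induced by restriction.

Let $\lambda_k$ be the complex line on which $z\in\TT$ acts by $z^{p^k}$. Its unit circle is $\TT/C_{p^k}$. The cofiber sequences $(\TT/C_{p^k})_+\to S^0\to S^{\lambda_k}$ give a tower of fiber sequences
\[
(S^{-\lambda_k}\ox W)^{h\TT}\longrightarrow W^{h\TT}\longrightarrow W^{hC_{p^k}}.
\]
The transition maps on the left are dual to the $p$th power maps $S^{\lambda_k}\to S^{\lambda_{k+1}}$. Apply Lemma \ref{lem:norm} to $S^{-\lambda_k}\ox W$. It shows that the fiber of \eqref{eq:res} at $X$ is
\[
\lim_k\Sigma\bigl(S^{-\lambda_k}\ox W(X)\bigr)_{h\TT}\simeq\lim_k\Sigma(S^{-\lambda_k}\ox V)_{hC_n}.
\]
It remains to show that this vanishes modulo $p$.

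Write $C_n=G\times G'$, where $G$ is a $p$-group and $|G'|$ is prime to $p$. On $p$-local spectra, $G'$-orbits agree with $G'$-fixed points and so commute with limits. It thus suffices to show that
\[
\lim_k\,(S^{-\lambda_k}\ox V)_{hG}/p=0.
\]
Once $p^k\geq|G|$, the group $G$ acts trivially on $\lambda_k$. From there on, every term of this tower is $\Sigma^{-2}V_{hG}/p$, and every transition map is multiplication by $p$. The composite of two such maps is null.
\end{proof}

\begin{prop}\label{prop:integral}
If $\THH(\C)$ is bounded below, then $\tau_n$ is an equivalence.
\end{prop}

\begin{proof}
Evaluate at $X$, and let $Z$ be the cofiber of $\tau_n$. By Proposition \ref{prop:padic}, every prime acts invertibly on $Z$. So $Z\simeq\map(H\Q,Z)$.

By Theorem \ref{thm:layers}, the composite $D_nK_\C\to\TC(W)\to W^{h\TT}$ is equivalent to the norm. We thus have a cofiber sequence
\[
Z\longrightarrow W^{t\TT}\longrightarrow\cofib\bigl(\TC(W)\to W^{h\TT}\bigr).
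\]
The middle term is complete by Lemma \ref{lem:complete}, since $V$ is bounded below. The last term is the cofiber of the bottom map of \eqref{eq:TC}, so it is complete as well. Hence $Z$ is complete, and $Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The map of towers \eqref{eq:compare} gives squares
\[
\begin{CD}
P_nK_\C(X)@>>>\Pi_n(X)\\
@VVV@VVV\\
K(\C)@>>>\TC(\C),
\end{CD}
\]
natural in $\C$, $X$ and $n$. By Proposition \ref{prop:padic} and induction on $n$, they are cartesian modulo every prime. By Proposition \ref{prop:integral}, they are cartesian when $\THH(\C)$ is bounded below.

Take $X=\emptyset$ and pass to the limit over $n$. The upper right corner becomes zero by Proposition \ref{prop:vanish}. The induced map of vertical cofibers is then a natural map
\[
\tau\colon\widehat K(\C)\to\TC(\C),
\]
whose restriction to $K(\C)$ is the cyclotomic trace. It is an equivalence modulo every prime, which proves (1).

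Now suppose that $\THH(\C)$ is bounded below. The limit square is then cartesian, so $\tau$ is an equivalence. Proposition \ref{prop:bb} identifies $\Pi_n$ with $P_n\TC_\C$. The cartesian squares above therefore say that $P_n\Kinv_\C$ is constant with value $\Kinv(\C)$. Finally, the tower of $\TC_\C$ converges at $\emptyset$ by Proposition \ref{prop:vanish}, and at simply connected finite complexes by Proposition \ref{prop:bb}. This proves (2).
\end{proof}

\end{document}
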